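\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\ve{\varepsilon}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title{Waring's problem for forms of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a form of even degree $k$ in $d$ variables which satisfies the necessary congruence conditions and which, up to real equivalence, stays in a compact part of the open cone of sums of $k$-th powers. We prove that $F$ is a sum of $O_d(k^d)$ $k$-th powers of integral linear forms once its minimum is large, whatever its other successive minima may be. This is a higher degree analogue of the Hsia--Kitaoka--Kneser theorem, and the order $k^d$ is best possible. The main tool is a multilinear estimate for large values of Weyl sums which is uniform over all boxes.
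\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Summary}

Given a form $F$ of degree $k$ in $d\ge2$ variables, we study the equation
\begin{equation}\label{0.1}
F(t)=(v_1\cdot t)^k+\cdots+(v_s\cdot t)^k,\qquad v_i\in\Z^d .
\end{equation}
Write $F=\sum_{|\nu|=k}\binom k\nu n_\nu t^\nu$ and identify $F$ with $n=(n_\nu)$. With $\Phi(v)=(v^\nu)_{|\nu|=k}$, equation \eqref{0.1} is the system $\sum_i\Phi(v_i)=n$ of $r$ equations. We use throughout the numbers
\begin{equation}\label{0.2}
r=\binom{k+d-1}{d-1},\qquad \kappa=\kappa(d,k)=\frac{kr}d=\binom{k+d-1}{d},\qquad \rho=\binom{k+d-2}{d-1}\le\kappa .
\end{equation}

The quadratic case is well understood. By the theorem of Hsia, Kitaoka and Kneser \cite{HKK}, a positive definite quadratic form which is everywhere locally a sum of $2d+3$ squares is such a sum over $\Z$, provided that
$$
\min F=\min\{F(t):t\in\Z^d\setminus\{0\}\}
$$
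is large in terms of $d$ (see \cite{EV} for fewer squares under further hypotheses). The remaining successive minima may be arbitrarily large compared with the first.

For $k>2$ the known results lack this feature. After work of Arkhipov and Karatsuba \cite{AK}, Parsell \cite{P} obtained an asymptotic formula for \eqref{0.1} when the $v_i$ range over a cube. The mean value theorems of \cite{PPW} and \cite{GZ} bring the number of summands in that setting to the order $k^{d+1}$ for fixed $d$ (see also \cite{PY}). Forms with unequal minima lead to boxes
\begin{equation}\label{0.3}
B(X)=\{v=(x_1,\dots,x_d)\in\Z^d:\ |x_j|\le X_j\},\qquad V=V(X)=X_1\cdots X_d .
\end{equation}
These were treated by Dietmann and Harvey \cite{DH} for $k=2$, and by Brandes \cite{Br} for general representing forms of any degree. There the number of variables grows with the ratio $\log\max X_j/\log\min X_j$. To our knowledge, no bound independent of this ratio has been available for $k>2$.

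We obtain such a bound. Let $\mathcal L\subset\Z^r$ be the group generated by $\Phi(\Z^d)$, and let $\mathcal C\subset\R^r$ be the cone of sums of $k$-th powers of real linear forms. Take $k$ even and fix a compact subset $\mathcal K$ of the interior of $\mathcal C$. Theorem \ref{T6} in Section 5 states that \eqref{0.1} is soluble for every $F\in\mathcal L$ which is $GL_d(\R)$-equivalent to a member of $\mathcal K$ and has large minimum, as soon as
\begin{equation}\label{0.4}
s\ge 4d^2\kappa .
\end{equation}
The statement is false for $s<\kappa$, so \eqref{0.4} is sharp up to the factor $4d^2$. It is deduced from an asymptotic formula, Theorem \ref{T5}, which is uniform in the shape of the box.

The difficulty is that the usual mean value estimate fails. For even $p$ one would like the $p$-th moment of $\sum_{v\in B(X)}e(\alpha\cdot\Phi(v))$ to be about $V^{p-\kappa}$. But the vectors with $x_1=0$ alone contribute
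\begin{equation}\label{0.5}
\gg (V/X_1)^{p-\rho},
\end{equation}
and $\rho<\kappa$ for $k\ge2$. Hence no fixed $p$ works for all boxes. We estimate instead the measure of the set where several sums with transversal supports all exceed $V/K$. Coordinates shorter than $K$ are frozen, and the others are shortened one at a time by integral shears. In this way every loss is a power of $K$, apart from a factor $X_1^\ve$.

Section 1 treats cubes, by means of the decoupling theorem of Guo and Zhang. Sections 2 and 3 contain the linear and the multilinear large values estimates. The circle method is applied in Section 4, and the local densities are bounded in Section 5.

\section{A mean value estimate in cubes}

In this section and the next, $d\ge2$ and $k\ge1$. Constants may depend on $k,d,\ve$. For $\alpha\in\T^r$ or $\R^r$ write $\alpha(v)=\alpha\cdot\Phi(v)$. Note that $\sum_\nu\nu_j=\kappa$ for each $j$, so that $\prod_\nu X^\nu=V^\kappa$.

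We need the following theorem from \cite{GZ}, in the form given in \cite[Theorem 1.1]{GZK}. For $d=2$ it is due to \cite{BDG}. Let $P$ be a power of $2$ and divide $[0,1]^{d-1}$ into cubes $\theta$ of side $1/P$. Let $g_\theta$ have Fourier support in the $P^{-k}$-neighborhood of $\{(\xi^\tau)_{1\le|\tau|\le k}:\xi\in\theta\}$. Then for $p\ge2$
\begin{equation}\label{1.1}
\Big\|\sum_\theta g_\theta\Big\|_p\ll P^{\gamma+\ve}\Big(P^{1-d}\sum_\theta\|g_\theta\|_p^p\Big)^{1/p},
\end{equation}
where $\gamma$ is the largest of the numbers
$$
\frac{d-1}2,\qquad j+\frac{d-1-j}p-\frac{jk}{(j+1)p}\binom{k+j}j\quad(1\le j\le d-1).
$$
We take $p=d\kappa$. The term $j=d-1$ then equals $d-2+1/d\ge(d-1)/2$, and those with $j<d-1$ are at most $d-2+1/p$. Thus $\gamma=(d-1)^2/d$.

Let $f(\alpha)=\sum_{|v|_\infty\le N}a(v)e(\alpha(v))$ with $|a|\le1$. We claim that
\begin{equation}\label{1.2}
\|f\|_{L^p(\T^r)}\ll N^{d-1+\ve}.
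\end{equation}
The maps $\alpha\mapsto l^k\alpha$ preserve measure and $\sum_l l^{-(d-1+\ve)}<\infty$, so we may assume that all $v$ are primitive. Fix $P$ large in terms of $\ve$. Permuting coordinates, changing signs and splitting $f$ into $O_P(\log 2N)$ parts, we may also assume that
$$
0\le x_j\le x_1,\qquad N_1\le x_1\le(1+P^{-k-1})N_1
$$
on the support of $a$.

Write $v=(x_1,x')$. For each $m\ge0$ partition $[0,1]^{d-1}$ into cubes $\theta$ of side $P^{-m}$, with lower corners $\xi_\theta$. Let $f_\theta$ be the part of $f$ with $x'/x_1\in\theta$, and put
$$
A_\theta v=\big(x_1,\ P^m(x'-x_1\xi_\theta)\big).
$$
A linear change of $\alpha$ turns the frequencies of $f_\theta$ into $N_1^{-k}\Phi(A_\theta v)=(x_1/N_1)^k(\xi^\tau)_{|\tau|\le k}$, with $\xi\in[0,1]^{d-1}$. The factor $(x_1/N_1)^k$ is $1+O(P^{-k-1})$. Multiply by a wide cutoff with small Fourier support and apply \eqref{1.1}, with the variable dual to $\tau=0$ held fixed. Then integrate in that variable and let the cutoff expand. For any set $S$ of children of $\theta$ we get
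\begin{equation}\label{1.3}
\Big\|\sum_{\theta'\in S}f_{\theta'}\Big\|_p\ll P^{\gamma+\ve}\max_{\theta'\in S}\|f_{\theta'}\|_p .
\end{equation}
(Decoupling a cone by small steps is a device of Pramanik and Seeger \cite{PS}.)

The lattice points are unevenly distributed among the cubes. We keep track of this by a height function of the kind introduced in \cite{EMM}. For a rational subspace $W$ of dimension $b\ge1$, let $\Delta_\theta(W)$ be the covolume of $A_\theta(W\cap\Z^d)$, and set
$$
h_\theta(W)=P^{-2db}\Delta_\theta(W)^{1/b},\qquad h_\theta=\min_Wh_\theta(W).
$$
For a child $\theta'$ the map $A_{\theta'}A_\theta^{-1}$ has the form $(x_1,x')\mapsto(x_1,P(x'-x_1\xi'))$, where $\xi'\in[0,1]^{d-1}$ runs over a grid of mesh $1/P$. Hence $\lambda=\Delta_{\theta'}(W)/\Delta_\theta(W)$ equals $P^{d-1}$ if $b=d$, and in general
\begin{equation}\label{1.4}
\lambda\asymp P^{b-1}L,\qquad L=1+P\operatorname{dist}\big((1,\xi'),A_\theta W\big).
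\end{equation}
In particular $1\ll\lambda^{1/b}\ll P$. So a subspace which realizes $h_{\theta'}$ for some child satisfies $h_\theta(W)\le P^2h_\theta$.

There is at most one such subspace in each dimension. Indeed, suppose that $W\ne W'$ both qualify, with dimension $b<d$ and $\dim(W+W')=b+i$. With $\Delta_\theta(0)=1$, the submodularity of covolume gives
$$
h_\theta^{2b}P^{4d(b^2+i^2)}\le\Delta_\theta(W\cap W')\Delta_\theta(W+W')\le\Delta_\theta(W)\Delta_\theta(W')\le h_\theta^{2b}P^{4b+4db^2},
$$
which is impossible.

Let $T_m$ be the maximum of $h_\theta^{d-1}\|f_\theta\|_p$ over the cubes of side $P^{-m}$. Fix such a cube, and sort its children into at most $d$ classes according to a subspace $W$ realizing $h_{\theta'}$. In the class of $W$,
$$
h_\theta^{d-1}\|f_{\theta'}\|_p\le T_{m+1}\lambda^{-(d-1)/b}.
$$
By \eqref{1.3}, the children with $\lambda\ge P^{b(d-1)/d}$ contribute $\ll P^\ve T_{m+1}$ to $h_\theta^{d-1}\|f_\theta\|_p$. For the others, $b<d$ and $L\ll P^{1-b/d}$. A dyadic value of $L$ is taken by $O(P^{b-1}L^{d-b})$ children, which by the triangle inequality contribute
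$$
\ll T_{m+1}\cdot P^{b-1}L^{d-b}(P^{b-1}L)^{-(d-1)/b}.
$$
The factor after $T_{m+1}$ is monotone in $L$. It is at most $1$ at $L=1$, since $b\le d-1$. At $L=P^{1-b/d}$ it equals $P^{b-1+(d-b)^2/d-\gamma}$. This is again at most $1$, because the exponent is convex in $b$ and vanishes at $b=1$ and $b=d-1$.

Hence $T_m\le P^{2\ve}T_{m+1}$ for large $P$. Once $P^m>N^2$, each $f_\theta$ contains at most one vector $v$, and if it does then $h_\theta\le|A_\theta v|\ll N$. So $T_m\ll N^{d-1}$ at that stage. Since $h_\theta\gg_P1$ for the unit cube, \eqref{1.2} follows. We record it as follows.

\begin{lemma}\label{L1}
For $|a|\le1$ and $p=d\kappa$,
$$
\int_{\T^r}\Big|\sum_{|v|_\infty\le N}a(v)e(\alpha(v))\Big|^pd\alpha\ll N^{d(p-\kappa)+\ve}.
$$
\end{lemma}

\section{Large values in arbitrary boxes}

Fix $\sigma\in(0,1]$, on which constants may now depend. Let $K\ge1$ and all $X_j\ge1$. We call $f(\alpha)=\sum a(v)e(\alpha(v))$ an \emph{$X$-sum} if $|a|\le1$ and $a$ is supported on the part of $B(X)$ where $|x_1|\ge\sigma X_1$.

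Above the critical exponent, Vinogradov's mean value theorem holds without loss (\cite{BDG}, \cite[Corollary 1.3]{W}; degrees $1$ and $2$ are classical). Use it with the even exponent $b(b+1)+2$, for which bounded coefficients may be inserted. For $|a_y|\le1$ and $Y\ge1$ this gives
\begin{equation}\label{2.1}
\mes\Big\{\vartheta\in\T^b:\Big|\sum_{|y|\le Y}a_ye(\vartheta_1y+\cdots+\vartheta_by^b)\Big|\ge\frac YK\Big\}\ll K^{b(b+1)+2}\,Y^{-b(b+1)/2}.
\end{equation}
We first apply \eqref{2.1} on a family of parallel lines.

\begin{lemma}\label{L2}
Let $2\le j\le d$, and assume that $X_l\ge C_0K$ for $l\ne1,j$, where $C_0$ is a large constant. For any $X$-sum $f$, the set of $\beta\in\R^r$ with
$$
|\beta_\nu|\le X_j^{\nu_j}X^{-\nu}\ \text{ for all }\nu,\qquad |f(\beta)|\ge V/K
$$
has measure $\ll K^{(d+4)\kappa}V^{-\kappa}$.
\end{lemma}

\begin{proof}
Write $v=(u,y)$ with $y=x_j$, and $\beta(v)=\sum_{b=0}^k\beta^{(b)}(u)y^b$. Here $\beta^{(b)}$ is a form of degree $k-b$ in $d-1$ variables, and $\beta^{(b)}(u)\ll1$ on the box. Let $D_b$ be the dimension of the space of such forms, and put $m=D_1$. Then $D_b$ is non-increasing in $b$, and
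\begin{equation}\label{2.2}
\sum_bbD_b=\kappa,\qquad\sum_b(k-b)D_b=(d-1)\kappa,\qquad m\le\kappa .
\end{equation}
Let $\tilde u=(x_l/X_l)_{l\ne j}$, and let $\phi_b(u)\in\R^{D_b}$ be the vector of monomials of degree $k-b$ in $\tilde u$. Call $(u_1,\dots,u_m)$ \emph{good} if, with a small constant $c$,
\begin{equation}\label{2.3}
\big|\det\big(\phi_b(u_1),\dots,\phi_b(u_{D_b})\big)\big|\ge cK^{-(k-b)D_b}\qquad(1\le b\le k).
\end{equation}

Let $\beta$ belong to our set. Let $U(\beta)$ consist of the $u$ for which the sum over $y$ is at least a small constant times $X_j/K$ in modulus. Then $U(\beta)$ has density $\gg1/K$ in the $u$-box.

Consider a form $Q$ of degree $n\ge1$ whose coefficient vector has norm $1$, and fix $x_1$ with $|x_1|\ge\sigma X_1$. As a polynomial in the remaining coordinates of $\tilde u$, the form $Q$ has norm $\gg1$. So the set $|Q(\tilde u)|\le\eta^n$ has relative volume $\ll\eta$, by \cite{BG}. By \cite{D} it contains a proportion $\ll\eta+(C_0K)^{-1}$ of the lattice points. (For $d=2$ it is empty when $\eta$ is small.)

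Now choose $u_1,u_2,\dots$ from $U(\beta)$ in turn. At step $i$, for each $b<k$ with $i\le D_b$, take for $Q$ a unit vector orthogonal to $\phi_b(u_1),\dots,\phi_b(u_{i-1})$, and take for $\eta$ a small multiple of $1/K$. At least half of $U(\beta)$ avoids all the corresponding sets. For such $u_i$, the vector $\phi_b(u_i)$ has distance $\gg K^{-(k-b)}$ from the span of its predecessors. Hence a proportion $\gg K^{-m}$ of all $m$-tuples are good and lie in $U(\beta)^m$.

By averaging, our measure is therefore $\ll K^m$ times the largest measure, over good tuples, of the set of $\beta$ with $u_1,\dots,u_m\in U(\beta)$. Fix a good tuple. For $b\ge1$ replace the coefficients of $\beta^{(b)}$ by the variables
$$
\vartheta_{i,b}=\beta^{(b)}(u_i)\ll1,\qquad i\le D_b .
$$
By \eqref{2.2} and \eqref{2.3}, the Jacobian and the trivial integration over $\beta^{(0)}$ together give a factor $\ll K^{(d-1)\kappa}(V/X_j)^{-\kappa}$.

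Let $b_i=\max\{b:i\le D_b\}$. On the line $u=u_i$, the coefficients of $y,\dots,y^{b_i}$ are the free variables $\vartheta_{i,b}$. The higher coefficients depend only on the $\vartheta_{i',b}$ with $i'<i$. So we may integrate in the order $i=m,\dots,1$, using \eqref{2.1} in degree $b_i$ each time. Since $\sum_ib_i(b_i+1)/2=\sum_bbD_b=\kappa$, these integrations give $K^{2\kappa+2m}X_j^{-\kappa}$. The total exponent of $K$ is $(d+1)\kappa+3m\le(d+4)\kappa$.
\end{proof}

Next we shorten one side of the box. Put
$$
\Psi(X,K)=V^\kappa\sup_f\ \mes\{\alpha\in\T^r:|f(\alpha)|\ge V/K\},
$$
the supremum being over $X$-sums. Let $j\ge2$ and $X_1\le H\le X_j$. Let $X'$ be obtained from $X$ on replacing $X_j$ by $H$, and put $V'=V(X')$. We claim that, with a suitable constant $C$,
\begin{equation}\label{2.4}
\Psi(X,K)\ll K^{(2d+5)\kappa}\,\Psi(X',CK)\qquad\text{if }X_l\ge CK\text{ for }l\ne1,j.
\end{equation}

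For $v$ in the support of $f$, let $M(v)$ be the number of integers $\ell$ with $|x_j-\ell x_1|\le H$. Then $M(v)\ge H/X_1$, and all these $\ell$ satisfy $|\ell|\le2X_j/(\sigma X_1)$. With $\ell$ running over this range,
$$
f=\frac{X_1}H\sum_\ell f_\ell,\qquad f_\ell(\alpha)=\sum_{|x_j-\ell x_1|\le H}\frac{H\,a(v)}{X_1M(v)}\,e(\alpha(v))\ll V'.
$$
Let $E=\{|f|\ge V/K\}$ and $E_\ell=\{|f_\ell|\ge2V'/(CK)\}$. Each $\alpha\in E$ lies in $E_\ell$ for a proportion $\gg1/K$ of the $\ell$. Hence
\begin{equation}\label{2.5}
\mes E\ll K\max_\ell\ \mes(E\cap E_\ell).
\end{equation}

Fix $\ell$ and take $x_j-\ell x_1$ as the new $j$-th coordinate. This acts on $\T^r$ by an automorphism. It makes $f_\ell$ an $X'$-sum, while the box carrying $f$ has its $j$-th side enlarged by a bounded factor. Let
$$
R=\{\beta\in\R^r:|\beta_\nu|\le cK^{-1}(X')^{-\nu}\},\qquad \mes R\asymp K^{-r}(V')^{-\kappa}.
$$
For small $c$ we have $|f_\ell|\ge V'/(CK)$ on $E_\ell+R$. Therefore
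\begin{align*}
\mes(E\cap E_\ell)\,\mes R&=\int_{\T^r}\mes\{\beta\in R:\alpha+\beta\in E\cap E_\ell\}\,d\alpha\\
&\le(V')^{-\kappa}\Psi(X',CK)\,\sup_\alpha\ \mes\{\beta\in R:\alpha+\beta\in E\}.
\end{align*}
By Lemma \ref{L2}, applied with coefficients $a(v)e(\alpha(v))$, the supremum is $\ll K^{(d+4)\kappa}V^{-\kappa}$. Together with \eqref{2.5} and $r+1\le(d+1)\kappa$, this proves \eqref{2.4}.

Now put $C_1=C^d$ and $H=\max(X_1,C_1K)$, and assume that $X_l\ge H$ for all $l\ge2$. Applying \eqref{2.4} for $j=2,\dots,d$ leads to the box $X''=(X_1,H,\dots,H)$. For this box
$$
\Psi(X'',C^{d-1}K)\ll X_1^\ve K^{d\kappa}.
$$
If $H=X_1$ this follows from Lemma \ref{L1}. Otherwise $V(X'')\ll K^d$ and it is trivial. As $(d-1)(2d+5)+d\le3d^2$, we arrive at the following estimate.

\begin{theorem}\label{T3}
Suppose that $X_l\ge\max(X_1,C_1K)$ for $2\le l\le d$. Then every $X$-sum satisfies
$$
\mes\{\alpha\in\T^r:|f(\alpha)|\ge V/K\}\ll X_1^\ve K^{3d^2\kappa}V^{-\kappa}.
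$$
\end{theorem}

\noindent{\bf Remark.} The case $X_1=1$, $x_1=1$ concerns polynomials of degree at most $k$ in $d-1$ variables, and carries no $\ve$-loss. We use it below for several values of $d$ and $k$.

\section{The multilinear estimate}

From now on $k\ge2$. The forms of degree $k-1$ on $\R^d$ make up a space of dimension $\rho$. We say that $\rho$ vectors are in \emph{general position} if no nonzero form of degree $k-1$ vanishes at all of them. The same then holds for forms of lower degree.

Let $1\le X_1\le\dots\le X_d$. Let $S_1,\dots,S_\rho\subset B(X)$ satisfy
\begin{equation}\label{3.1}
\begin{gathered}
\text{every tuple in }S_1\times\dots\times S_\rho\text{ is in general position,}\\
\text{and }|x_1|\ge\sigma X_1\text{ throughout at least one }S_i .
\end{gathered}
\end{equation}
Let $c_i$ be nonzero integers, and $f_i(\alpha)=\sum_{v\in S_i}a_i(v)e(c_i\alpha(v))$ with $|a_i|\le1$. For arbitrary $K\ge1$ we estimate the measure of
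$$
E=\{\alpha\in\T^r:|f_i(\alpha)|\ge V/K\text{ for all }i\le\rho\}.
$$
Let $j$ be the number of sides with $X_l<C_2K$, where $C_2$ is a large constant. If $j=0$, apply Theorem \ref{T3} to the sum singled out in \eqref{3.1}. If $j=d$, then $\mes E\le1\ll K^{d\kappa}V^{-\kappa}$.

Assume $1\le j<d$. Write $v=(u,y)$ with $u\in\Z^j$, and put $Y=X_{j+1}\cdots X_d$. If $\alpha\in E$, then for each $i$ a proportion $\gg1/K$ of the $u$ in the box satisfy
\begin{equation}\label{3.2}
\Big|\sum_ya_i(u,y)e(c_i\alpha(u,y))\Big|\gg Y/K .
\end{equation}
By averaging, there are $u_1,\dots,u_\rho$ in the projections of $S_1,\dots,S_\rho$ such that
\begin{equation}\label{3.3}
\mes E\ll K^\rho\mes(E_1\cap\dots\cap E_\rho),
\end{equation}
where $E_i$ is defined by \eqref{3.2} with $u=u_i$.

Now let $D_b$ be the dimension of the space of forms of degree $k-b$ in $j$ variables. We can renumber so that, for $1\le b\le k$, the evaluations at $u_1,\dots,u_{D_b}$ are linearly independent on that space. Indeed, by \eqref{3.1} the evaluations at all the $u_i$ span the dual space in each degree up to $k-1$. Points which are independent in some positive degree remain so in the next, as one sees on multiplying by a linear form vanishing at none of them. So we start from a basis in degree $1$ and extend it degree by degree.

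Write
$$
\alpha(u,y)=\sum_{|\tau|\le k}\alpha_\tau(u)y^\tau,
$$
with $\alpha_\tau$ a form of degree $k-|\tau|$. Under Haar measure the $\alpha_\tau$ are independent. For $\tau\ne0$, the values $c_i\alpha_\tau(u_i)$ with $i\le D_{|\tau|}$ are given by linearly independent characters, so they are independent and uniform on $\T$.

Let $i\le D_1$ and $b_i=\max\{b:i\le D_b\}$. Condition on all $\alpha_\tau$ with $|\tau|>b_i$, and on all $c_{i'}\alpha_\tau(u_{i'})$ with $i'<i$ and $\tau\neq0$. This determines the events $E_{i'}$ for $i'<i$. It leaves the coefficients $c_i\alpha_\tau(u_i)$ with $1\le|\tau|\le b_i$ independent and uniform.

Apply Theorem \ref{T3} in dimension $d-j+1$ and degree $b_i$, with the box $(1,X_{j+1},\dots,X_d)$. This is permitted when $C_2$ is large. It bounds the conditional probability of $E_i$ by
$$
\ll K^{3d^2\kappa_i}Y^{-\kappa_i},\qquad\kappa_i=\kappa(d-j+1,b_i)=\sum_{|\tau|\le b_i}\tau_1 .
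$$
Moreover
$$
\sum_{i\le D_1}\kappa_i=\sum_{|\tau|\le k}D_{|\tau|}\tau_1=\sum_{|\nu|=k}\nu_{j+1}=\kappa .
$$
Thus \eqref{3.3} is $\ll K^{\rho+3d^2\kappa}Y^{-\kappa}$. Since $V\ll K^{d-1}Y$ and $\rho\le\kappa$, all three cases give the same conclusion.

\begin{theorem}\label{T4}
Assume \eqref{3.1}. Then for all $1\le X_1\le\dots\le X_d$ and all $K\ge1$,
$$
\mes\Big\{\alpha\in\T^r:\min_{i\le\rho}|f_i(\alpha)|\ge V/K\Big\}\ll X_1^\ve K^{(3d^2+d)\kappa}V^{-\kappa}.
$$
\end{theorem}

\noindent{\bf Remarks.}

(i) By \eqref{0.5}, the corresponding bound for the single sum over $B(X)$ is false, whatever power of $K$ is allowed.

(ii) Condition \eqref{3.1} plays the part of the highly non-singular coefficient matrices in the theory of diagonal systems. The triangular integration used here and in Lemma \ref{L2} is familiar from that theory (cf.\ \cite{BP}).

\section{A uniform asymptotic formula}

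Let $s\ge4d^2\kappa$. Call an $s$-tuple of vectors in $\R^d$ \emph{nondegenerate} if any $\rho$ of its members are in general position. This condition is open and $GL_d(\R)$-invariant. Fix nonzero integers $c_i$. Fix also nonzero $w_i\in C_c^\infty(\R^d)$ with $|w_i|\le1$, such that every tuple in $\prod_i\supp w_i$ is nondegenerate. Constants may depend on these data.

For $g\in GL_d(\R)$ and $n\in\Z^r$ put
$$
R_g(n)=\sum_{\substack{v_1,\dots,v_s\in\Z^d\\ \sum c_i\Phi(v_i)=n}}\ \prod_iw_i(g^{-1}v_i),\qquad\mu(g)=\min_{t\in\Z^d\setminus\{0\}}|g^Tt| .
$$
The map $(z_i)\mapsto\sum c_i\Phi(z_i)$ is a submersion wherever $\rho$ of the $z_i$ are in general position. For if $\alpha$ annihilates its differential, then the partial derivatives of the form $\alpha(\cdot)$ vanish at these points, and so $\alpha=0$. Hence the image of the measure $\prod w_i(g^{-1}z_i)\,dz$ under this map has a smooth density $\mathfrak J_g$. We also set
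$$
S_i(q,a)=q^{-d}\sum_{v\bmod q}e\Big(\frac{c_i\,a\cdot\Phi(v)}q\Big),\qquad
\mathfrak S(n)=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\(a,q)=1}}e\Big(-\frac{a\cdot n}q\Big)\prod_iS_i(q,a).
$$

By reduction theory, $g=g_0\operatorname{diag}(X)h$ with $g_0\in GL_d(\Z)$, $X_1\le\dots\le X_d$, and $h$ in a fixed compact set. Rescaling $X$, we arrange that $h(\supp w_i)\subset[-1,1]^d$. Then $\mu(g)\asymp X_1$ and $|\det g|\asymp V$. The substitution $v\mapsto g_0v$ reduces matters to $g_0=1$. Assume that $X_1$ is large. We have
$$
R_g(n)=\int_{\T^r}e(-\alpha\cdot n)\prod_if_i(\alpha)\,d\alpha,\qquad f_i(\alpha)=\sum_vw_i(g^{-1}v)e(c_i\alpha(v)).
$$

No linear hyperplane meets $\rho$ of the sets $\supp w_i$. By compactness, any $\rho$ of the $f_i$ therefore satisfy \eqref{3.1} with a fixed $\sigma>0$.

Put $Q=X_1^{1/(2r+4)}$. Let $\mathfrak M$ be the union of the disjoint arcs
$$
\alpha=a/q+\beta,\qquad q\le Q,\quad(a,q)=1,\quad|\beta_\nu|\le QX^{-\nu}.
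$$

\subsection{Minor arcs}
Suppose that $|f_i(\alpha)|\ge V/K$ with $K=X_1^{\delta_1}$, where $\delta_1>0$ is small. Given $\nu$, write $v^\nu=x_{j_1}\cdots x_{j_k}$ and apply Weyl differencing in the directions $j_1,\dots,j_{k-1}$, with steps $y_l\ll X_{j_l}$. The phase becomes linear, and the coefficient of $x_{j_k}$ is $c_i\nu!\,\alpha_\nu y_1\cdots y_{k-1}$. Summing over $x_{j_k}$, we find that
$$
\|c_i\nu!\,\alpha_\nu y_1\cdots y_{k-1}\|\le K^{O(1)}/X_{j_k}
$$
for a proportion $K^{-O(1)}$ of the steps.

Recall Vinogradov's lemma (see \cite[Lemma 3.2]{GT}). If $\|\vartheta y\|\le\eta$ for a proportion $\omega$ of the integers $|y|\le Y$, where $\eta$ and $1/Y$ are small compared with $\omega$, then $\|q\vartheta\|\ll\omega^{-O(1)}\eta/Y$ for some $1\le q\ll\omega^{-O(1)}$. Apply it to $y_{k-1},\dots,y_1$ in turn, fixing $q$ each time by the pigeonhole principle. This gives $q_\nu\le K^{O(1)}$ with $\|q_\nu\alpha_\nu\|\le K^{O(1)}X^{-\nu}$. Taking the product of the $q_\nu$, we see that $\alpha\in\mathfrak M$ if $\delta_1$ is small enough.

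Let $M(\alpha)$ be the $\rho$-th largest of the numbers $|f_i(\alpha)|/V$. Then $\prod|f_i|\ll V^sM^{s-\rho+1}$, and $M<X_1^{-\delta_1}$ off $\mathfrak M$. Also $s-\rho\ge(3d^2+d)\kappa$. Applying Theorem \ref{T4} to each dyadic range of $M$, we obtain
\begin{equation}\label{4.1}
\int_{\T^r\setminus\mathfrak M}\prod_i|f_i|\,d\alpha\ll V^{s-\kappa}X_1^{\ve-\delta_1}.
\end{equation}

\subsection{Major arcs}
Let $I_i(\zeta)=\int w_i(h^{-1}z)e(c_i\zeta(z))\,dz$. On $\mathfrak M$, splitting into residue classes and comparing sums with integrals gives
$$
f_i(a/q+\beta)=VS_i(q,a)\,I_i\big((X^\nu\beta_\nu)_\nu\big)+O(VQ^2/X_1).
$$
Since $\mes\mathfrak M\ll Q^{2r+1}V^{-\kappa}$, the errors contribute $O(V^{s-\kappa}/Q)$. We also have the standard bounds (\cite[Chapter 2]{ACK}, \cite[Chapter VIII]{S})
\begin{equation}\label{4.2}
S_i(q,a)\ll q^{-1/k+\ve},\qquad I_i(\zeta)\ll(1+|\zeta|)^{-1/k}.
\end{equation}
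As $s/k\ge4dr>r+3$, the sum over $q$ and the integral over $\beta$ converge absolutely. They may be completed with an error $O(V^{s-\kappa}/Q)$. By Fourier inversion the completed expression is $\mathfrak S(n)\mathfrak J_g(n)$. Combining this with \eqref{4.1} gives the formula we need.

\begin{theorem}\label{T5}
Let $k,d\ge2$ and $s\ge4d^2\kappa$, and let $c_i,w_i$ be as above. There is $\delta>0$ such that, for all $n\in\Z^r$ and all $g\in GL_d(\R)$ with $\mu(g)$ sufficiently large,
$$
R_g(n)=\mathfrak S(n)\,\mathfrak J_g(n)+O\big(|\det g|^{s-\kappa}\mu(g)^{-\delta}\big).
$$
The implied constant is independent of $n$ and $g$.
\end{theorem}

\section{On a theorem of Hsia, Kitaoka and Kneser}

\begin{theorem}\label{T6}
Let $k$ be even, $d\ge2$ and $s\ge4d^2\binom{k+d-1}d$. Let $\mathcal K$ be a compact subset of the interior of $\mathcal C$. There is $m_0=m_0(k,d,s,\mathcal K)$ with the following property. If $F\in\mathcal L$ satisfies
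$$
F(t)=F_0(g^Tt)\ \text{ for some }F_0\in\mathcal K,\ g\in GL_d(\R),\qquad\text{and}\qquad\min F\ge m_0,
$$
then $F$ is a sum of $s$ $k$-th powers of integral linear forms. The number of representations is $\gg|\det g|^{s-\kappa}$.
\end{theorem}

We apply Theorem \ref{T5} with all $c_i=1$, and must bound the two densities from below.

\subsection{The singular series}
We have $\mathfrak S(n)=\prod_p\chi_p$, where $\chi_p$ is the $p$-adic density of solutions. By \eqref{4.2}, $\chi_p=1+O(p^{-2})$ uniformly in $n$. So it suffices to bound each $\chi_p$ from below, uniformly for $n\in\mathcal L$.

The lattice $\mathcal L$ has rank $r$. Choose $u_1,\dots,u_r\in\Z^d$ such that the $\Phi(u_l)$ give a basis of $\mathcal L/p\mathcal L$. They then form a $\Z_p$-basis of $\mathcal L\otimes\Z_p$, and $n=\sum_la_l\Phi(u_l)$ with $a_l\in\Z_p$. By \cite[Lemmas 2.13 and 2.15]{V} we can write
$$
a_l=t_{l,1}^k+\dots+t_{l,4k}^k,\qquad t_{l,i}\in\Z_p,\quad t_{l,1}\in\Z_p^\times .
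$$
The $4kr=4d\kappa\le s$ vectors $t_{l,i}u_l$, completed by zero vectors, solve the system over $\Z_p$.

Differentiating at $t_{l,1}u_l$ in the direction $u_l$ gives a unit multiple of $k\Phi(u_l)$. So the image of the Jacobian contains $k\mathcal L\otimes\Z_p$, whose index in $\Z_p^r$ is independent of $n$. Hensel's lemma now gives $\chi_p\gg_p1$. Hence
\begin{equation}\label{5.1}
\mathfrak S(n)\gg1\qquad(n\in\mathcal L).
\end{equation}

\subsection{The singular integral}
Every interior point $n_0$ of $\mathcal C$ has the form $\sum_{i\le s}\Phi(z_i)$ with $(z_i)$ nondegenerate. To see this, take $z_1,\dots,z_{s-r}$ small and such that any $\rho$ of them are in general position. Then $n_0-\sum_{i\le s-r}\Phi(z_i)$ lies in $\mathcal C$, and by Carath\'eodory's theorem it is a sum of $r$ further terms.

Let $I$ be a set of $\rho$ indices. Choose a set $J$ of $\rho$ indices up to $s-r$, disjoint from $I$. Move the $z_i$ with $i\in I$ slightly, into general position. Since $(z_i)_{i\in J}\mapsto\sum_J\Phi(z_i)$ is a submersion, a small change of the $z_i$ with $i\in J$ restores the sum $n_0$. General position is an open condition, so all sets $I$ can be treated in succession.

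Take nonnegative $w_i$ with small supports and $w_i(z_i)>0$. Then $\mathfrak J_1$ is positive at $n_0$, and hence bounded below on a neighborhood of $n_0$. Finitely many such neighborhoods cover $\mathcal K$, so finitely many systems of weights suffice.

\subsection{Conclusion}
Let $n$ and $n_0$ correspond to $F$ and $F_0$. The matrix $g$ acts on $\R^r$ with determinant $(\det g)^\kappa$ and carries $n_0$ to $n$. For one of our systems of weights, therefore,
\begin{equation}\label{5.2}
\mathfrak J_g(n)=|\det g|^{s-\kappa}\,\mathfrak J_1(n_0)\gg|\det g|^{s-\kappa}.
\end{equation}
Interior points of $\mathcal C$ are positive definite forms. So $F_0(t)\asymp|t|^k$ uniformly on $\mathcal K$, and $\min F\asymp\mu(g)^k$. By \eqref{5.1} and \eqref{5.2}, the main term in Theorem \ref{T5} dominates once $\min F$ is large. This proves Theorem \ref{T6}.

\medskip
\noindent{\bf Remarks.}

(i) By Section 5.1, a rational form belongs to $\mathcal L$ exactly when it is a sum of $s$ $k$-th powers of linear forms over every $\Z_p$. Theorem \ref{T6} is thus a local--global principle.

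(ii) If $\mathcal K$ has an interior point, then $N^k\mathcal K$ contains $\gg N^{d\kappa}$ elements of $\mathcal L$. Their representations involve only vectors $v_i\ll N$, which form $O(N^{ds})$ tuples. So the theorem fails for $s<\kappa$. We have not tried to optimize the factor $4d^2$.

(iii) For $k=2$ the interior of $\mathcal C$ is a single $GL_d(\R)$-orbit, and $\mathcal K$ imposes no restriction. For $k\ge4$ we do not treat forms which approach the boundary of $\mathcal C$ modulo $GL_d(\R)$.

\end{document}
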